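\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\XX}{\mathcal X}
\newcommand{\MM}{\mathsf M}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Incompressible limit on the torus]{Incompressible limit for the unforced non-isentropic Euler system on the torus with generic initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the low Mach number limit of the non-isentropic Euler system on $\TT^d$, $d\ge2$, with ill-prepared data and entropy variations of order one. For a residual set of initial data in $H^s$, we prove that the solutions converge to the solution of the averaged system derived formally by M\'etivier and Schochet, on the whole lifespan of the latter. The equations are not modified by any force or noise. The main difficulty is that the averaged vector field is discontinuous where two acoustic frequencies cross, so that a whole open set of trajectories might run into a crossing. We exclude this by a Liouville theorem in infinite dimension: once a paradifferential symbol is added to the unknowns, the Lagrangian equations become conjugate to a smoothing differential equation, and a product measure is then transported with bounded compression.
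\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A perfect gas with variable entropy, moving in the periodic box $\TT^d=(\RR/2\pi\mathbb Z)^d$ at Mach number $\eps$, is governed by
\begin{equation}\label{phys}
\left\{\begin{array}{l}
\partial_t\rho+\dv(\rho v)=0,\\
\rho(\partial_tv+v\cdot\nabla v)+\frac1{\gamma\eps^2}\nabla(\rho\theta)^\gamma=0,\\
\partial_t\theta+v\cdot\nabla\theta=0.
\end{array}\right.
\end{equation}
Here $\rho$ is the density, $v$ the velocity, $\gamma>1$ the adiabatic exponent, and $\theta=e^{S/\gamma}$, where $S$ is the entropy. Put $\bar\gamma=\frac{\gamma-1}2$ and define $c$ by $(\rho\theta)^{\bar\gamma}=1+\eps\bar\gamma c$. Then $W=(v,c,\theta)$ solves the symmetrizable system
\begin{equation}\label{E}
\left\{\begin{array}{l}
\partial_tv+v\cdot\nabla v+\theta\,(\eps^{-1}+\bar\gamma c)\nabla c=0,\\
\partial_tc+v\cdot\nabla c+(\eps^{-1}+\bar\gamma c)\dv v=0,\\
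\partial_t\theta+v\cdot\nabla\theta=0.
\end{array}\right.
\end{equation}
We are interested in the limit $\eps\to0$ for ill-prepared data, that is, when $\dv v$ and $\nabla c$ are initially of order one.

When $\theta\equiv1$ the limit is the incompressible Euler system. This goes back to Klainerman and Majda \cite{KM} for well-prepared data. For ill-prepared data in the whole space, Ukai \cite{U} showed that the acoustic waves disperse, and Hmidi and Sulaiman \cite{HS} carried this argument down to the critical space $B^2_{2,1}(\RR^2)$. As the latter authors point out, the torus is a different problem because of resonances. There the waves persist, but for $\theta\equiv1$ they can be filtered by a fixed group and they do not act on the mean flow \cite{S94}.

For variable entropy, M\'etivier and Schochet \cite{MS1} obtained bounds independent of $\eps$, and proved convergence in $\RR^d$. Alazard \cite{A05} treated exterior domains. On the torus the acoustic operator depends on the unknown $\theta$, its eigenvalues move in time, and the waves exert a force on the mean flow. In \cite{MS2}, M\'etivier and Schochet derived formally the limit equations expected for generic data. They justified the averaging for a class of ordinary differential equations, including some Fourier truncations of the Euler system, and for the Euler system itself in dimension one. The case $d\ge2$ was left open; see the surveys \cite{A08,S05}. A formal study of the viscous case is given in \cite{BDGL}, and singular differential equations of the kind produced by eigenvalue crossings are studied in \cite{BDG}. The purpose of this paper is to prove the generic convergence for $d\geq2$.

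Let us describe the limit equations. Let $0<\lambda_1^2\le\lambda_2^2\le\cdots$ be the eigenvalues of $A_\theta=-\dv(\theta\nabla\,\cdot)$ on functions with zero mean, and let $(\phi_j)$ be a real orthonormal basis of eigenfunctions. Every pair $(v,c)$ can be written as
\begin{equation}\label{exp}
v=u+\theta\sum_j\frac{a_j}{\lambda_j}\nabla\phi_j,\qquad c=\bar c+\sum_jb_j\phi_j,\qquad \dv u=0,\quad \bar c\in\RR.
\end{equation}
We write $u=P_\theta v$, and we call $I_j(W)=(a_j^2+b_j^2)/(2\lambda_j)$ the \emph{action} of the $j$-th mode. The averaged system is
\begin{equation}\label{A}
\left\{\begin{array}{l}
\theta^{-1}(\partial_tu+u\cdot\nabla u)+\nabla\pi=G\,\nabla\theta,\qquad \dv u=0,\\
\partial_t\theta+u\cdot\nabla\theta=0,
\end{array}\right.
\qquad G=\sum_j\frac{I_j}{2\lambda_j(\theta)}|\nabla\phi_j(\theta)|^2,
\end{equation}
where the $I_j$ are constants. It describes an inhomogeneous incompressible fluid with potential energy $\sum_jI_j\lambda_j(\theta)$.

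Throughout the paper $d\ge2$, $s>\frac d2+1$ is an integer, and $\XX=\{(v,c,\theta)\in H^s:\theta>0\}$. A \emph{solution} of \eqref{A} on $[0,T]$ is bounded in $H^s$, Lipschitz in time with values in $H^{s-1}$, and such that $\lambda_j(\theta(t))$ is simple for all $t$ whenever $I_j\neq0$. It is \emph{issued from} $W_0\in\XX$ if its initial value is $(P_{\theta_0}v_0,\theta_0)$ and $I_j=I_j(W_0)$. We denote by $T^*(W_0)$ the supremum of the times $T$ such that, for all small $\eps$ and all data in a neighbourhood of $W_0$, the solutions of \eqref{E} exist on $[0,T]$ and are uniformly bounded in $H^s$. This time is positive by \cite{MS1}, or by Proposition \ref{energy} below.

\begin{thm}\label{main}
There is a dense $G_\delta$ subset $\mathcal G$ of $\XX$ such that the following holds for every $W_0\in\mathcal G$.
\begin{enumerate}
\item For every $T<T^*(W_0)$, the system \eqref{A} has a unique solution on $[0,T]$ issued from $W_0$. The spectrum of $A_{\theta(t)}$ is simple at all times. If $T^*(W_0)<\infty$, then
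$$\limsup_{t\to T^*(W_0)}\|(u,\theta)(t)\|_{H^s}=\infty.$$
\item Let $\eps_n\to0$, and let $W_n$ be solutions of \eqref{E} with $\eps=\eps_n$ and $W_n(0)\to W_0$ in $H^s$. Then, for every $T<T^*(W_0)$,
\begin{equation}\label{conv}
\left\{\begin{array}{ll}
(P_{\theta_n}v_n,\theta_n)\to(u,\theta)&\text{in }C([0,T];H^{s'})\text{ for all }s'<s,\\
v_n\rightharpoonup u&\text{weakly-$*$ in }L^\infty_TH^s,\\
I_j(W_n(t))\to I_j(W_0)&\text{uniformly on }[0,T]\text{, for every }j.
\end{array}\right.
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}
\item Genericity concerns the initial data only. No smallness is assumed, and the whole family converges. By the first assertion, the convergence lasts as long as the limit stays in $H^s$.
\item Theorem \ref{general} gives an explicit criterion for convergence when finitely many modes are excited, and shows that the data satisfying it are dense.
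\item Our notion of genericity is topological. Measures are used only for finitely many modes. We do not prove an almost-everywhere statement for infinitely many modes, nor a rate of convergence.
\end{enumerate}
\end{rem}

The proof meets two difficulties. The first is that the actions are conserved only if the limit trajectory avoids the crossings $\lambda_j=\lambda_{j+1}$ and spends no time on the resonances $\lambda_j+\lambda_k=\lambda_l$, whereas this trajectory is not known in advance. We show that a solution of \eqref{A} with finitely many modes, which avoids the crossings and passes transversally through the resonances, attracts all solutions of \eqref{E} with nearby data as $\eps\to0$. A category argument of the type introduced by Orlicz \cite{O} then reduces Theorem \ref{main} to the density of such solutions.

This density is the second and principal difficulty. The crossings have codimension two, so a generic path misses them. But we can only choose the starting point of the path, and the vector field in \eqref{A} is discontinuous precisely on the crossings. Transversality theorems therefore do not apply. In finite dimension one concludes with Liouville's theorem, as in Aizenman's work \cite{Ai}. Here there is no Lebesgue measure. Product measures are suited to vector fields with values in a smoother space \cite{Cr}, while the linearization of \eqref{A} acts on high frequencies by a noncompact operator which depends on the whole past of the trajectory.

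Our idea is to make this operator one of the unknowns. In Lagrangian coordinates the equations read $\dot X=T_bX$ up to a smoother term, where $T_b$ is a paradifferential operator of order zero. We adjoin a symbol $h$ solving $\dot h=-h\#b$, so that the time derivative of $T_hX$ is smoother than $X$. The new unknown needs its own measure, and one might fear an infinite regress. It stops after one step, because the principal part of $h$ solves a pointwise linear equation and can be straightened by a paraproduct with its own inverse. This last device is inspired by Shavgulidze's quasi-invariant measures on groups of diffeomorphisms \cite{Sh}.

Section 2 collects facts on the acoustic operator and on paradifferential calculus. Section 3 contains the energy estimates, the averaging, and the study of crossings and resonances. The Liouville theorem is proved in Section 4. In Section 5 we state a more precise result, deduce Theorem \ref{main} from it, and prove it.

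\section{Basic Tools}

Constants may always depend on positive upper and lower bounds for $\theta$; these bounds are preserved by transport. We denote by $C_+$ the open cone of positive functions in $C(\TT^d)$.

\subsection{The acoustic operator}
For $U=(v,c)$ we set
$$\LL U=\LL_\theta U=(\theta\nabla c,\dv v),\qquad \|U\|_\theta^2=\int(\theta^{-1}|v|^2+c^2).$$
The operator $\LL$ is skew-adjoint for this norm. With the notation \eqref{exp}, let $z_j=a_j+ib_j$ and $U^{ac}=U-(u,\bar c)$. Then
\begin{equation}\label{z}
z_j(\LL U)=-i\lambda_jz_j(U),\qquad \|\LL^kU^{ac}\|_\theta^2=2\sum_j\lambda_j^{2k+1}I_j.
\end{equation}
The acoustic energy is $E(W)=\sum_j\lambda_jI_j$. By the min-max principle, $\lambda_j$ is locally Lipschitz on $C_+$, and $\lambda_j(\theta)$ is comparable to $\lambda_j(1)$ uniformly in $j$.

We use analytic perturbation theory \cite{K}. Let $\mu$ be an eigenvalue of $A_{\theta_*}$, with orthonormal eigenbasis $\phi_1,\dots,\phi_p$ (relabelled). For $\theta$ near $\theta_*$ in $C_+$, project this basis on the corresponding spectral subspace of $A_\theta$ and orthonormalize it symmetrically. This gives analytic maps $\phi_a(\theta)\in H^1$ and $\MM_{ab}(\theta)=\int\theta\nabla\phi_a\cdot\nabla\phi_b$. The eigenvalues of $\MM(\theta)$ are those of $A_\theta$ near $\mu$. Let $\mathcal R$ be $(A_{\theta_*}-\mu)^{-1}$ on the orthogonal complement of the eigenspace, and $0$ on the eigenspace. At $\theta_*$ we have
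\begin{equation}\label{pert}
\begin{gathered}
d\phi_a(\chi)=\mathcal R\dv(\chi\nabla\phi_a),\qquad d\MM_{ab}(\chi)=\int\chi\nabla\phi_a\cdot\nabla\phi_b,\\
d^2\MM_{ab}(\chi,\chi)=2\int\chi\nabla\phi_b\cdot\nabla d\phi_a(\chi).
\end{gathered}
\end{equation}
If $\theta\in H^k$ with $k\ge s$, then $\phi_j\in H^{k+1}$, and $P_\theta$ is bounded on $H^k$ and on $H^{k-1}$. We need tame versions of these facts.

\begin{lem}\label{ell}
Let $k\ge s$ be an integer and let $\theta,Y,U\in H^k$. Then
\begin{align*}
\|Y\|_{H^k}&\lesssim\|\dv Y\|_{H^{k-1}}+\|\curl(Y/\theta)\|_{H^{k-1}}+\|\theta\|_{H^k}\|Y\|_{L^\infty},\\
\|U\|_{H^k}&\lesssim\|\LL^kU\|_{L^2}+\|\curl(v/\theta)\|_{H^{k-1}}+\|\theta\|_{H^k}\|U\|_{L^\infty}.
\end{align*}
In both inequalities the last term can be replaced by $C(\|\theta\|_{H^k})$ times the $L^2$ norm.
\end{lem}
\begin{proof}
Expand $\LL^kU$ and $\nabla^{k-1}\curl(v/\theta)$. The terms in which $\theta$ is not differentiated agree, up to powers of $\theta$, with the same expressions for $\theta=1$. Hence they control $\|\nabla^kU\|_{L^2}$. The other terms are bounded by products $|\partial^{\alpha_1}\theta|\cdots|\partial^{\alpha_i}\theta||\partial^\beta U|$ of total order $k$, with $|\beta|<k$. By the Gagliardo--Nirenberg inequalities their $L^2$ norm is at most
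$$C\big(\|\theta\|_{H^k}\|U\|_{L^\infty}\big)^{1-|\beta|/k}\|U\|_{H^k}^{|\beta|/k},$$
and Young's inequality gives the second estimate. The first is proved in the same way. For the last assertion, interpolate $L^\infty$ between $L^2$ and $H^k$.
\end{proof}

Applying the lemma to $U^{ac}$, and to $Y=\theta\nabla\phi_j$ first with $k=s$, we obtain
\begin{equation}\label{eig}
\|U^{ac}\|_{H^s}^2\le C(\|\theta\|_{H^s})\sum_j\lambda_j^{2s+1}I_j,\qquad
\|\nabla\phi_j\|_{H^k}\le C(j,k,\|\theta\|_{H^s})\|\theta\|_{H^k}.
\end{equation}
In particular $\nabla\phi_j$ is bounded. So if $\lambda_j$ is simple, \eqref{pert} gives
\begin{equation}\label{lip}
|d\lambda_j(\chi)|+\|d\phi_j(\chi)\|_{H^1}\le C\|\chi\|_{L^2},
\end{equation}
where $C$ depends on $j$, on $\|\theta\|_{H^s}$ and on the distance from $\lambda_j$ to the other frequencies.

\subsection{Paradifferential operators}
Fix an integer $R$. A \emph{symbol of order $\mu$} is a matrix-valued sum $a=\sum_{0\le j<R}a_j(x,\xi)$, where $a_j$ is homogeneous of degree $\mu-j$ in $\xi\ne0$. Let $|a|_L$ be the sum of the $C^L$ norms of the $a_j$ on $\TT^d\times S^{d-1}$. With the usual Littlewood--Paley operators, we put
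$$T_af=\sum_{q\ge3}(S_{q-3}a)(x,D)\Delta_qf.$$
Thus $\mathrm{Id}-T_1$ is infinitely smoothing. If $a,b$ have orders $\mu,\mu'$, then $a\#b$ denotes the sum $\sum_\beta\frac{(-i)^{|\beta|}}{\beta!}\partial_\xi^\beta a\,\partial_x^\beta b$ with the terms of degree $\le\mu+\mu'-R$ removed.

We use the following results of Bony \cite{B}; see also \cite{M}, and \cite{AM} for the periodic setting. There is $L=L(d,R)$ such that, for every real $k$:
\begin{enumerate}
\item[(P1)] $T_a$ maps $H^{k+\mu}$ to $H^k$, with norm $\lesssim|a|_L$.
\item[(P2)] $T_aT_b-T_{a\#b}$ maps $H^{k+\mu+\mu'-R}$ to $H^k$, with norm $\lesssim|a|_L|b|_L$.
\item[(P3)] If $F$ is smooth and $Z$ is bounded in $H^k$, $k\ge R+d$, then $F(Z)-T_{F'(Z)}Z$ is bounded in $H^{k+R}$.
\item[(P4)] If $a=a(x)$ and $k>0$, then $\|af-T_af\|_{H^k}\lesssim\|a\|_{H^k}\|f\|_{L^\infty}$.
\end{enumerate}
We take $L$ large enough for these statements to hold on $\TT^{2d}$ as well.

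\section{Preliminaries}

\subsection{Energy estimates}
The first assertion below is due to M\'etivier and Schochet \cite{MS1}. We give a proof because we also need the second.

\begin{prop}\label{energy}
Let $0<\eps\le1$.
\begin{enumerate}
\item If $\|W(0)\|_{H^s}\le M$, the solution of \eqref{E} exists and is bounded in $H^s$ by $C(M)$ on an interval $[0,\delta(M)]$, with $\delta(M)>0$.
\item If $\|W\|_{W^{1,\infty}}\le K$ on $[0,T]$, then $\|W(t)\|_{H^s}\le C(K)e^{C(K)t}\|W(0)\|_{H^s}$ on $[0,T]$.
\end{enumerate}
The constants do not depend on $\eps$.
\end{prop}
\begin{proof}
By approximation we may work with smooth solutions. Let $D=\partial_t+v\cdot\nabla$, $\omega=\curl(v/\theta)$ and
$$\mathcal E=\|U\|_\theta+\|\LL^sU\|_\theta+\|\omega\|_{H^{s-1}}+\|\theta\|_{H^s}.$$
By Lemma \ref{ell} and the tame product estimates, $\mathcal E$ is equivalent to $\|W\|_{H^s}$, with constants depending on $K$. Since $DU+(\eps^{-1}+\bar\gamma c)\LL U=0$,
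$$\big(D+(\eps^{-1}+\bar\gamma c)\LL\big)\LL^sU=[D,\LL^s]U-\bar\gamma[\LL^s,c]\LL U.$$
We have $D\theta=0$ and $[D,\partial_i]=-\partial_iv\cdot\nabla$. So the right side is a sum of powers of $\theta$ times products $\prod\partial^{\alpha_i}W$ with at least two factors, $|\alpha_i|\ge1$ and $\sum|\alpha_i|=s+1$. Its $L^2$ norm is at most $C(K)\|W\|_{H^s}$. The singular term disappears from the energy identity because $\LL$ is skew-adjoint.

Next, $D(v/\theta)$ is a gradient, so $D\omega$ is bilinear in $\nabla v$ and $\nabla(v/\theta)$. The usual transport estimates for $\omega$ and $\theta$ now give $\mathcal E'\le C(K)\mathcal E$, which proves (2). The last assertion of Lemma \ref{ell} bounds $\|W\|_{H^s}$, hence $K$, by a function of $\mathcal E$. This proves (1).
\end{proof}

\begin{prop}\label{stab}
Let $(u,\theta)$ solve \eqref{A} on $[0,T]$. Assume that $I_j=0$ for $j>N$ and that $\lambda_1,\dots,\lambda_N$ are simple on $[0,T]$.
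\begin{enumerate}
\item If $\|(u,\theta)\|_{L^\infty_TH^s}\le K$ and $(u,\theta)\in C([0,T];H^m)$ with $m\ge s$, then
$$\|(u,\theta)(t)\|_{H^m}\le e^{C|t-t'|}\|(u,\theta)(t')\|_{H^m}.$$
Here $C$ depends on $K,m,N$ and the actions, but not on the spectral gaps.
\item Let $(u^n,\theta^n)$ be solutions of \eqref{A} on $[0,T_n]\subset[0,T]$, with actions $I_j^n$, uniformly bounded in $H^s$. Assume that $(u^n,\theta^n)(0)\to(u,\theta)(0)$ in $L^2$ and that $\sum_j\lambda_j(1)|I_j^n-I_j|\to0$. Then $\sup_{[0,T_n]}\|(u^n-u,\theta^n-\theta)\|_{L^2}\to0$. In particular $(u,\theta)$ is unique.
\end{enumerate}
\end{prop}
\begin{proof}
The acceleration $Y=\partial_tu+u\cdot\nabla u$ satisfies
$$\|Y\|_{L^2}\le C,\qquad \dv Y=\partial_iu^j\partial_ju^i,\qquad\curl(Y/\theta)=\nabla G\wedge\nabla\theta.$$
Lemma \ref{ell} and \eqref{eig}, used first with $k=s$ and then with $k=m$, give $\|Y\|_{H^m}\le C\|(u,\theta)\|_{H^m}$. The transport estimates then give (1).

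For (2), let $\delta$ denote the difference between the two solutions. Modulo a gradient,
$$\frac1{\theta^n}\big(\partial_t\delta u+u^n\cdot\nabla\delta u+\delta u\cdot\nabla u\big)+\delta(\theta^{-1})Y=\delta G\,\nabla\theta^n-\delta\theta\,\nabla G.$$
Also $\partial_t\delta\theta+u^n\cdot\nabla\delta\theta=-\delta u\cdot\nabla\theta$. As long as $\|\delta\theta\|_{L^\infty}$ is small, \eqref{lip} shows that $\delta G$ is the sum of a term of size $O(\|\delta\theta\|_{L^2})$ in $L^2$ and of a term tending to zero in $L^1$. Hence $y=\int(|\delta u|^2/\theta^n+|\delta\theta|^2)$ satisfies $y'\le Cy+o(1)$. We conclude by Gronwall's lemma, interpolation and a continuity argument.
\end{proof}

\subsection{Averaging}
We describe the fast oscillations by a Young measure invariant under the frozen acoustic flow, as is done for ordinary differential equations in \cite{AV}.

\begin{prop}\label{aver}
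Let $W_n$ be solutions of \eqref{E} with $\eps_n\to0$, bounded in $C([0,T];H^s)$, and let $W_n(0)\to W_0$ in $\XX$. Along a subsequence, the first two limits in \eqref{conv} hold for some pair $(u,\theta)$, and $E(W_n(t))$ converges uniformly to some $E(t)$. The pair $(u,\theta)$ solves the equations \eqref{A} with $G$ replaced by some $\overline G\in L^\infty_TH^s$, and
\begin{equation}\label{Edot}
E'=\int\overline G\,\partial_t\theta.
\end{equation}
Let $\mathcal I$ be a compact interval on which $\lambda_1(\theta(t)),\dots,\lambda_N(\theta(t))$ are simple. For $j\le N$, $I_j(W_n(t))$ converges uniformly on $\mathcal I$ to a Lipschitz function $I_j(t)$. Set $E_>=E-\sum_{j\le N}\lambda_jI_j\ge0$. Almost everywhere on $\mathcal I$,
\begin{equation}\label{Gtail}
\Big\|\overline G-\sum_{j\le N}\frac{I_j}{2\lambda_j}|\nabla\phi_j|^2\Big\|_{L^1}\le CE_>,
\end{equation}
with $C$ independent of $N$. Moreover
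\begin{equation}\label{Idot}
\sum_{j\le N}|I_j'|\le C_{N,\mathcal I}\,E_>
\end{equation}
at almost every time of $\mathcal I$ at which $\lambda_j+\lambda_k\ne\lambda_l$ for all $j,k\le N$ and $l\ge1$.
\end{prop}
\begin{proof}
\emph{Step 1: compactness.} Let $\mathbb P$ be the Leray projector. The time derivatives of $\theta_n$ and $\mathbb P(v_n/\theta_n)$ are bounded in $H^{s-1}$, and $P_{\theta_n}v_n=P_{\theta_n}(\theta_n\mathbb P(v_n/\theta_n))$. Ascoli's theorem gives the first limit in \eqref{conv}.

The $U_n(t)$ lie in a closed ball of $H^s$, which is compact in $C^1$. After extraction they generate a Young measure $(\nu_t)$ on this ball. We denote its averages by $\langle\cdot\rangle$. Let $\Phi$ be a product of linear forms $U\mapsto\int U\cdot e_i$. Then
$$\eps_n\frac d{dt}\Phi(U_n)=-d\Phi(U_n)\LL_{\theta_n}U_n+O(\eps_n),$$
so $\langle d\Phi(U)\LL_{\theta(t)}U\rangle=0$ for almost every $t$. By separability, the exceptional set of times can be chosen independent of the $e_i\in L^2$. Write $z^+=z$ and $z^-=\bar z$. By \eqref{z},
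\begin{equation}\label{nonres}
\langle z_{j_1}^\pm\cdots z_{j_p}^\pm\rangle=0\qquad\text{unless}\qquad\pm\lambda_{j_1}\pm\dots\pm\lambda_{j_p}=0.
\end{equation}

\emph{Step 2: the slow equations.} Omit the index $n$ and let $r=(\rho\theta-1)/\eps=c+O(\eps)$. Then
\begin{equation}\label{r}
\partial_tr+\dv(rv)+\eps^{-1}\dv v=0,\qquad \partial_tv+v\cdot\nabla v+\theta\nabla\big(\eps^{-1}r+\tfrac{\gamma-2}2r^2\big)=O(\eps).
\end{equation}
The mean of $r$ is conserved. Hence, $\nu_t$-almost surely, the slow part of $U$ is $U^0=(u(t),\bar c_0)$. By \eqref{nonres}, $\langle v\rangle=u$, which gives the second limit in \eqref{conv} and the equation for $\theta$. Write $v=u+\theta\nabla\psi$ and $\overline G=\frac12\langle|\nabla\psi|^2\rangle$. Then
$$\langle v\cdot\nabla(v/\theta)\rangle=u\cdot\nabla(u/\theta)+\theta\nabla\overline G.$$
Since $D(v/\theta)$ is a gradient, we obtain the momentum equation.

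The conserved energy of \eqref{phys} is $\int(\frac12\rho|v|^2+\Pi_\eps(r))$, where $\Pi_\eps(0)=0$ and $\Pi_\eps'(r)=\frac{(1+\eps r)^{\gamma-1}-1}{(\gamma-1)\eps}$. It equals $\frac12\|U\|_\theta^2+O(\eps)$. Thus $E(W_n)$ converges uniformly and $E+\int|u|^2/(2\theta)$ is constant. With the momentum equation, this gives \eqref{Edot}.

\emph{Step 3: the actions.} Fix $j\le N$ and omit this index. On $\mathcal I$ and for large $n$, the quantities $\lambda,\phi$ attached to $\theta_n(t)$ are $C^1$ in time. Their derivatives $\dot\lambda=-d\lambda(v\cdot\nabla\theta)$ and $\dot\phi=-d\phi(v\cdot\nabla\theta)$ are linear in $v$. Let $\alpha=\int v\cdot\nabla\phi=\lambda a$ and $\beta=\int r\phi=b+O(\eps)$. By \eqref{r},
$$\dot\alpha=-\eps^{-1}\lambda^2\beta+Q_1+O(\eps),\qquad\dot\beta=\eps^{-1}\alpha+Q_2+O(\eps),$$
where
$$Q_1=\int\Big(v\cdot\nabla\dot\phi-(v\cdot\nabla v)\cdot\nabla\phi-\tfrac{\gamma-2}2\lambda^2c^2\phi\Big),\qquad Q_2=\int c\,(\dot\phi+v\cdot\nabla\phi).$$
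The derivative of $\alpha^2/(2\lambda^3)+\beta^2/(2\lambda)=I_j(W_n)+O(\eps)$ is therefore $\mathcal C(U)+O(\eps)$, with the cubic form
$$\mathcal C=\frac{aQ_1}{\lambda^2}+\frac{bQ_2}\lambda-\frac{\dot\lambda}{2\lambda^2}(3a^2+b^2).$$
It follows that $I_j(W_n)$ converges uniformly to $I_j=\langle|z_j|^2\rangle/(2\lambda_j)$, and that $I_j'=\langle\mathcal C\rangle$.

Split $U=U^0+U^\le+U^>$, where $U^\le$ contains the first $N$ modes. Then $E_>=\frac12\langle\|U^>\|_\theta^2\rangle$. By \eqref{nonres}, $\langle a_j^2\rangle=\lambda_jI_j$ and $\langle a_ja_l\rangle=0$ for $j\le N$, $l\ne j$. This gives \eqref{Gtail}.

Every term of $\mathcal C$ contains a factor $a_j$ or $b_j$. So the terms with two factors $U^0$ have zero average. Among the terms with one factor $U^0$, only those quadratic in the $j$-th mode can contribute. To compute them, let $w=a\lambda^{-1}\theta\nabla\phi$ and $\lambda'=-d\lambda(u\cdot\nabla\theta)$. An integration by parts, using $\dv u=0$ and $A_\theta\phi=\lambda^2\phi$, gives
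$$\int(u\cdot\nabla w+w\cdot\nabla u)\cdot\nabla\phi=\frac a\lambda\int(u\cdot\nabla\theta)|\nabla\phi|^2=-2a\lambda'.$$
Moreover
$$\int u\cdot\nabla\dot\phi=\int w\cdot\nabla\dot\phi=\int\phi\dot\phi=\int\dot\phi=\int\phi\,u\cdot\nabla\phi=0.$$
The terms in question thus add up to $\frac{\lambda'}{2\lambda^2}(a^2-b^2)$ plus a multiple of $\bar c_0ab$. Their average vanishes, because $\langle z_j^2\rangle=0$.

The terms with no factor $U^0$ and at most one factor $U^>$ have zero average at nonresonant times, by \eqref{nonres}. Finally,
$$|Q_1(U^>)|+|Q_2(U^>)|\le C\|U^>\|_{L^2}^2.$$
This follows from \eqref{lip}, together with one integration by parts in the convection term, where for $w=\theta\nabla\psi$ we have $w\cdot\nabla w=(w\cdot\nabla\theta)\nabla\psi+\frac12\theta^2\nabla|\nabla\psi|^2$. This proves \eqref{Idot}.
\end{proof}

\subsection{Crossings and resonances}
We call a set of positive functions in $H^s$ \emph{thin} if it is covered by the zero sets of countably many smooth submersions from open subsets of $C_+$ to $\RR^2$. By the Lindel\"of property, it is enough to find one such submersion near each point of the set.

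The first part of the next proposition is a non-crossing rule in the tradition of Uhlenbeck \cite{Uh}. The natural transversality hypothesis can fail, as Colin de Verdi\`ere observed for Laplace--Beltrami operators \cite{CdV}. Greilhuber and Kepplinger \cite{GK} proved that for those operators it fails only on a set of infinite codimension. We need less, and second variations will suffice.

\begin{prop}\label{thin}
The following sets are thin.
\begin{enumerate}
\item The set of $\theta$ for which $A_\theta$ has a multiple eigenvalue.
\item For given $j,k,l$, the set of $\theta$ for which $\lambda_j,\lambda_k,\lambda_l$ are simple and the function $\Omega=\lambda_j+\lambda_k-\lambda_l$ satisfies $\Omega=0$ and $d\Omega=0$.
\end{enumerate}
\end{prop}
\begin{proof}
We work at a point $\theta\in H^s$, where the eigenfunctions are $C^2$. Let $\chi_n=\zeta(x)\cos(n\kappa\cdot x)$, with $\zeta$ smooth and $\kappa\in\mathbb Z^d\setminus\{0\}$, and let $e=\kappa/|\kappa|$. The function
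$$y_n=-\frac{\zeta\,(e\cdot\nabla\phi_a)}{n|\kappa|\theta}\sin(n\kappa\cdot x)$$
satisfies $(A_\theta-\mu)y_n-\dv(\chi_n\nabla\phi_a)\to0$ in $H^{-1}$. Hence $d\phi_a(\chi_n)-y_n\to0$ in $H^1$. By \eqref{pert} and the Riemann--Lebesgue lemma, for each fixed $\chi$,
\begin{equation}\label{lam}
d\MM(\chi_n)\to0,\quad d^2\MM(\chi_n,\chi)\to0,\quad d^2\MM_{ab}(\chi_n,\chi_n)\to-\int\frac{\zeta^2}\theta(e\cdot\nabla\phi_a)(e\cdot\nabla\phi_b).
\end{equation}
We shall use the following observation twice.
\begin{enumerate}
\item[$(*)$] Suppose that $d^2F(\chi_n,\chi)\to0$ for each $\chi$, and that $d^2F(\chi_n,\chi_n)\to\ell\ne0$. Then for $n'\gg n\gg1$ the map $(dF(\chi_n),dF(\chi_{n'}))$ is a submersion at $\theta$.
\end{enumerate}
Indeed, its differential in the directions $\chi_n,\chi_{n'}$ is close to $\ell\,\mathrm{Id}$.

(1) It suffices to consider the set where a given $\lambda_j$ begins a cluster of multiplicity exactly $p\ge2$. Locally this set is $\{\MM^\circ=0\}$, where $\MM^\circ$ is the trace-free part of $\MM$. We split it according to the rank of $d\MM^\circ$, which at such points does not depend on the choice of basis. If the rank is at least two, two entries of $\MM^\circ$ form the required submersion.

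Suppose that the rank is at most one. After an orthogonal change of basis, the range of $d\MM^\circ$ consists of diagonal matrices, so $d\MM_{12}=0$ at $\theta$. By unique continuation, each set $\{\nabla\phi_a\ne0\}$ is open and dense. We can therefore choose $\zeta$ and $\kappa$ so that $d^2\MM_{12}(\chi_n,\chi_n)\to\ell\ne0$. If the rank is zero, we apply $(*)$ to $F=\MM_{12}$. If it is one, choose an entry $F_1$ of $\MM^\circ$ and a function $\chi$ with $dF_1(\chi)=1$ at $\theta$, and put
$$F_2=dF_1(\chi)\,d\MM_{12}(\chi_n)-dF_1(\chi_n)\,d\MM_{12}(\chi).$$
Both $F_1$ and $F_2$ vanish on the rank-one part of our set. By \eqref{lam}, the differential of $(F_1,F_2)$ in the directions $\chi,\chi_n$ tends to $\mathrm{diag}(1,\ell)$.

(2) Let $\sum\pm$ denote the sum over $j,k,l$ with signs $+,+,-$. By \eqref{lam},
$$d^2\Omega(\chi_n,\chi_n)\to-\int\frac{\zeta^2}{2\theta}\,Se\cdot e,\qquad S=\sum\pm\lambda^{-1}\nabla\phi\otimes\nabla\phi.$$
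In view of $(*)$, it suffices to show that $S\not\equiv0$. Suppose that $S\equiv0$. Then its trace vanishes, and the identity
$$2\dv(\theta\nabla\phi\otimes\nabla\phi)=-\lambda^2\nabla(\phi^2)+\theta\nabla|\nabla\phi|^2$$
shows that $\sum\pm\lambda\phi^2$ is constant. Its integral is $\Omega=0$, so $\lambda_l\phi_l^2=\lambda_j\phi_j^2+\lambda_k\phi_k^2$. Since $\phi_l$ changes sign, Hopf's lemma provides a point where $\phi_l=0$ and $\nabla\phi_l\ne0$. At this point $\phi_j=\phi_k=0$. Taking the Laplacian there, and then the trace of $S$, we find
$$\lambda_l|\nabla\phi_l|^2=\lambda_j|\nabla\phi_j|^2+\lambda_k|\nabla\phi_k|^2\le\max(\lambda_j,\lambda_k)^2\lambda_l^{-1}|\nabla\phi_l|^2.$$
This contradicts $\lambda_l=\lambda_j+\lambda_k$.
\end{proof}

\section{A Liouville theorem}

In this section the actions $I_1,\dots,I_N\ge0$ are fixed, and $I_j=0$ for $j>N$.

\begin{defi}
A solution of \eqref{A} on $[0,T]$ is \emph{$N$-regular} if at every time:
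\begin{enumerate}
\item $\lambda_1,\dots,\lambda_N$ are simple;
\item whenever $\lambda_j+\lambda_k=\lambda_l$ with $j,k\le N$, the frequency $\lambda_l$ is simple and $\frac d{dt}(\lambda_j+\lambda_k-\lambda_l)\ne0$.
\end{enumerate}
\end{defi}

Only finitely many $l$ are involved. Hence a solution which is close in $C([0,T];H^s)$ to an $N$-regular one is itself $N$-regular. The key result of the paper is the following.

\begin{thm}\label{liou}
Let $m>s$ be a sufficiently large integer. For every $M$ there is $\tau>0$ with the following property. Suppose that
$$\dv u_*=0,\qquad\|(u_*,\theta_*)\|_{H^m}\le M,\qquad\theta_*\ge1/M.$$
Then every $H^m$-neighbourhood of $(u_*,\theta_*)$ contains the initial value of an $N$-regular solution of \eqref{A} belonging to $C([0,\tau];H^m)$.
\end{thm}

The essential point is that $\tau$ depends neither on the neighbourhood nor on the spectral gaps of $\theta_*$. We first treat discontinuous vector fields with rapidly decreasing coordinates, and then bring \eqref{A} to this form.

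\subsection{Smoothing vector fields}

\begin{lem}\label{hilb}
Let $\mathcal B$ be the open ball of radius $3\varrho$ centred at $0$ in $\ell^2$, and let $\mathcal U\subset\mathcal B$ be open. Let $V=V_0+\sum_{a=1}^p\sigma_aV_a$, where $V_a\in C^2(\mathcal B;\ell^2)$ and $\sigma_a\in C^1(\mathcal U)$. Denoting by $V_{a,n}$ the $n$-th coordinate of $V_a$, assume that
$$|V_{a,n}|\le Cn^{-3},\qquad\|d^2V_a\|\le C,\qquad|\sigma_a|\le C,\qquad d\sigma_a(V_a)=0.$$
Let $(F_i)$ and $(\Omega_i)$ be countable families of $C^1$ submersions, defined on open subsets of $\mathcal B$, with values in $\RR^2$ and $\RR$ respectively. Assume that $\mathcal B\setminus\mathcal U\subset\bigcup_i\{F_i=0\}$.

Then there is $\tau=\tau(C,p,\varrho)>0$ such that every neighbourhood of $0$ contains a point whose trajectory under $V$ exists on $[0,\tau]$, avoids all the sets $\{F_i=0\}$, and is transversal to all the sets $\{\Omega_i=0\}$.
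\end{lem}
\begin{proof}
Consider the compact boxes
$$Q=\{y:|y_n|\le\varrho n^{-1}\},\qquad Q'=\{y:|y_n|\le\varrho(n^{-1}-\tfrac12n^{-3})\}.$$
Let $\mu$ be the product of the uniform probability measures on the sides of $Q$. Since $\prod(1-\frac12n^{-2})>0$, every neighbourhood of $0$ meets $Q'$ in a set of positive measure. We show that almost every point of $Q'$ has the stated properties.

Choose $\tau$ so that $\tau|V_n|\le\frac12\varrho n^{-3}$. Trajectories starting in $Q'$ then stay in $Q$ up to time $\tau$, as long as they exist. A trajectory which stops before or at time $\tau$ has a limit, and this limit lies in $Q\setminus\mathcal U$. Let $\Phi_t$ be the flow, and let $Q'_t$ be the set of points of $Q'$ whose trajectory exists in $\mathcal U$ on $[0,t]$. We claim that
\begin{equation}\label{compr}
\mu\{y\in Q'_t:\Phi_t(y)\in Z\}\le C\mu(Z)\qquad\text{for all Borel sets }Z\text{ and all }t\le\tau.
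\end{equation}
Taylor's formula in the $n$-th variable, with step $\varrho n^{-3/2}$, gives $|\partial_nV_{a,n}|\le Cn^{-3/2}$ on $Q$. Let $\Pi_k$ be the projection on the first $k$ coordinates. Since $d\sigma_a(V_a)=0$, the divergence of $\Pi_kV$ in these coordinates is
$$\sum_{n\le k}\Big(\partial_nV_{0,n}+\sum_a\sigma_a\partial_nV_{a,n}\Big)-\sum_ad\sigma_a\big((1-\Pi_k)V_a\big).$$
The first sum is bounded on $Q\cap\mathcal U$, independently of $k$. The second tends to zero uniformly on compact subsets of $Q\cap\mathcal U$.

Let $K\subset Q'_t$ be compact. The field $V$ is locally Lipschitz on $\mathcal U$, and $\Pi_kV\to V$ uniformly. So for large $k$ the flow $\Phi^k$ of $\Pi_kV$ is defined on $[0,t]\times K$, stays in a fixed compact subset of $Q\cap\mathcal U$, and converges uniformly to $\Phi$. Liouville's formula in $\RR^k$ and Fubini's theorem give, for continuous $f\ge0$,
$$\int_Kf\circ\Phi_t^k\,d\mu\le e^{Ct+o(1)}\int_Qf\,d\mu,$$
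with $C$ independent of $K$. Letting $k\to\infty$ and exhausting $Q'_t$, we obtain \eqref{compr}.

Now let $F$ be one of the given submersions, with values in $\RR^q$, $q\in\{1,2\}$. At any zero of $F$ in $Q$, some $q\times q$ minor of $dF$ is nonzero. On a small ball $\mathcal N$ around this zero, $F$ is Lipschitz, and uniformly bi-Lipschitz in the corresponding $q$ coordinates. By Fubini's theorem,
$$\mu(\mathcal N\cap\{|F|<\delta\})\le C\delta^q.$$
In particular almost no trajectory starts on $\mathcal N\cap\{F=0\}$. Let $t_\delta(y)$ be the time which the trajectory of $y$ spends in $\mathcal N\cap\{|F|<\delta\}$ before time $\tau$. By \eqref{compr}, $\int_{Q'}t_\delta\,d\mu\le C\delta^q$. Fatou's lemma gives
$$\liminf_{\delta\to0}\delta^{-q}t_\delta(y)<\infty\qquad\text{for almost every }y\in Q'.$$
Suppose that the trajectory reaches $\mathcal N\cap\{F=0\}$ at a positive time, possibly its final time. Its speed is bounded, so $t_\delta\ge c\delta$ for small $\delta$. For $q=2$ this happens only on a null set. If $q=1$ and the contact is tangential, then $t_\delta/\delta\to\infty$, which again happens only on a null set. Countably many balls $\mathcal N$ cover all the zero sets, and the lemma follows.
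\end{proof}

\subsection{Lagrangian formulation}
Fix $(u_*,\theta_*)$ as in Theorem \ref{liou}. In the rest of this section, all bounds and radii depend only on $d,m,M,N$ and the actions. A \emph{smooth} map is one with bounded derivatives of each order.

By the min-max principle there is $N_1$ such that $\lambda_{N_1}^2(\theta_*)\ge\lambda_N^2(\theta_*)+1$. Hence, for some $N'\in[N,N_1)$,
$$\lambda_{N'+1}^2(\theta_*)-\lambda_{N'}^2(\theta_*)\ge1/N_1.$$
Our unknown is $X=(\eta-\mathrm{id},\beta,\vartheta,\alpha)$, where $\eta$ is a diffeomorphism, $\beta$ and $\vartheta$ are functions, and $\alpha$ is a covector field. It varies in a small ball of $H^m$ centred at
$$X_*=(0,0,\theta_*,u_*/\theta_*).$$
We do not require $\eta$ to preserve volume. Let $J=D\eta$ and $\nabla^\eta=J^{-T}\nabla$, and define $\dv^\eta$ and $\curl^\eta$ accordingly. We associate with $X$ the Eulerian pair $\theta=\vartheta\circ\eta^{-1}$, $u=\tilde u\circ\eta^{-1}$, where $\tilde u$ is determined by
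$$\tilde u=\vartheta J^{-T}(\alpha+\beta\nabla\vartheta-\nabla\tilde\pi),\qquad\dv^\eta\tilde u=0.$$
This is an elliptic equation for $\tilde\pi$ with coefficients in $H^{m-1}$. Therefore $\tilde u\in H^{m-1}$ depends smoothly on $X$.

The operator $A^X=-\dv^\eta(\vartheta\nabla^\eta\,\cdot)$ is conjugate to $A_\theta$, and depends smoothly on $X$ as an operator from $H^m$ to $H^{m-2}$. Project $\phi_1(\theta_*),\dots,\phi_{N'}(\theta_*)$ on the spectral subspace of its first $N'$ positive eigenvalues, and orthonormalize for the measure $\det J\,dx$. Thanks to the gap, we obtain functions $\varphi_a\in H^m$ and a symmetric matrix $\MM$, smooth in $(\eta,\vartheta)$, with $A^X\varphi_a=\sum_b\MM_{ab}\varphi_b$. Put $w_a=\nabla^\eta\varphi_a$.

Let $\mathcal U$ be the open set where $\lambda_1,\dots,\lambda_N$ are simple, and let $e_j$ be the unit eigenvectors of $\MM$. On $\mathcal U$,
$$G\circ\eta=\sum_{a,b\le N'}\sigma_{ab}\,w_a\cdot w_b,\qquad\sigma=\sum_{j\le N}\frac{I_j}{2\lambda_j}\,e_j\otimes e_j.$$
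The matrix $\sigma$ is bounded, is $C^1$ on $\mathcal U$, and depends only on $(\eta,\vartheta)$. Consider the differential equation
\begin{equation}\label{ode}
\dot X=B_0(X)+\sum_{a,b}\sigma_{ab}B_{ab}(X),\qquad B_0=\Big(\tilde u,\frac{|\tilde u|^2}{2\vartheta^2},0,0\Big),\quad B_{ab}=(0,w_a\cdot w_b,0,0).
\end{equation}
Its solutions give solutions of \eqref{A}. Indeed, $\eta$ is transported by $u$ and $\vartheta$ is constant, so $\theta$ is transported by $u$. Moreover, modulo gradients,
$$\dot\beta\,\nabla\vartheta=\partial_t(J^T\tilde u/\vartheta)=J^T\big[\theta^{-1}(\partial_tu+u\cdot\nabla u)\big]\circ\eta+\frac{|\tilde u|^2}{2\vartheta^2}\nabla\vartheta,$$
which is the momentum equation.

The fields $B_0$ and $B_{ab}$ lose no derivative, as in the work of Ebin and Marsden \cite{EM}. We also need their paralinearization.

\begin{lem}\label{para}
Fix $R$. There is $L_1=L_1(d,R)$ such that the following holds for large $m$, when $B$ is any of the fields $B_0,B_{ab}$. The map $X\mapsto B(X)$ is smooth from $H^m$ to $H^m$. There is a symbol $b=b(X)$ of order $0$, whose components depend smoothly on $X$ with values in $C^{m-L_1}(\TT^d\times S^{d-1})$, such that
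\begin{equation}\label{pl}
\|B(X)-T_{b(X)}X\|_{H^{m+R}}\le C.
\end{equation}
\end{lem}
\begin{proof}
The collection $Y=(\tilde u,(w_a),(\varphi_a))$ is smooth in $X$ with values in $H^{m-1}$. It satisfies
\begin{gather*}
\dv^\eta\tilde u=0,\qquad\curl^\eta(\tilde u/\vartheta)=J^{-T}(\curl\alpha+\nabla\beta\wedge\nabla\vartheta)J^{-1},\\
\dv^\eta(\vartheta w_a)=-\sum_b\MM_{ab}\varphi_b,\qquad\curl^\eta w_a=0,\qquad\nabla^\eta\varphi_a=w_a.
\end{gather*}
After expanding the derivatives of $\vartheta$, this takes the form
\begin{equation}\label{sys}
\mathcal D(J)Y=\mathcal K(X,\nabla X,Y,\MM).
\end{equation}
Here $\mathcal K$ is a smooth function of its arguments, and
$$\mathcal D(J)Y=(\dv^\eta\tilde u,\ \curl^\eta\tilde u,\ \dv^\eta w_a,\ \curl^\eta w_a,\ \nabla^\eta\varphi_a)$$
is a first-order operator with injective symbol.

Let $\mathcal D_0=\mathcal D(\mathrm{Id})$, and let $\mathcal D_0^{-1}$ be a Fourier multiplier of order $-1$ which inverts it on the left on nonzero frequencies. If $\overline Y$ is the mean of $Y$, then
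$$Y=\overline Y+\mathcal D_0^{-1}\mathcal K+\mathcal D_0^{-1}(\mathcal D_0-\mathcal D(J))Y.$$
The last operator has small norm on both $H^{m-1}$ and $H^m$, and $\mathcal K$ is smooth in $X$ with values in $H^{m-1}$. By the Neumann series, $Y$ is smooth in $X$ with values in $H^m$. Since $B$ is a smooth pointwise function of $(X,Y)$, the first assertion follows.

Now apply (P3) to \eqref{sys}, with $Z=(X,\nabla X,Y,\nabla Y)\in H^{m-1}$ and with $\MM$ as a parameter. We find that $T_\epsilon Y+T_{\epsilon'}X$ is bounded in $H^{m-1+R}$, where $\epsilon$ and $\epsilon'$ are polynomials of degree one in $\xi$. The principal part $\epsilon_0$ of $\epsilon$ is the symbol of $\mathcal D(J)$. So there is a symbol $p$ of order $-1$ with $p\#\epsilon=1$. It is obtained by taking $p_0=(\epsilon_0^*\epsilon_0)^{-1}\epsilon_0^*$, and then solving each of the successive equations $p_j\epsilon_0=f_j$ by $p_j=f_jp_0$. By (P1) and (P2), $Y+T_{p\#\epsilon'}X$ is bounded in $H^{m+R}$.

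Applying (P3) to $B$ and using (P2) once more, we get \eqref{pl} with
$$b=\partial_XB-(\partial_YB)\#(p\#\epsilon').$$
The components of $b$ are smooth functions of $\xi$, of $\MM$, and of the derivatives of $(X,Y)$ up to an order depending only on $R$. This gives the remaining assertion.
\end{proof}

\begin{rem}\label{lwp}
In particular, \eqref{ode} can be solved locally in $\mathcal U$ by the Picard theorem. Thus \eqref{A} has a solution in $C_tH^m$ for data in $H^m$ whose first $N$ frequencies are simple. Its time of existence is bounded below in terms of the $H^m$ norm and of the first $N$ gaps.
\end{rem}

\subsection{Proof of Theorem \ref{liou}}
\emph{Step 1: the additional unknowns.} Take $R=6d$, and put
$$m_j=L+2d+3R(R-j)\qquad(0\le j<R).$$
We assume that $m\ge m_0+R+L_1$. We identify $S^{d-1}$ with the unit sphere in $(-\pi,\pi)^d\subset\TT^d$. If $f$ is a function on $\TT^d\times S^{d-1}$, we extend it to $\TT^{2d}$ by
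$$\widetilde f(x,\zeta)=\chi(|\zeta|)f(x,\zeta/|\zeta|),\qquad\chi\in C_c^\infty(\tfrac12,2),\quad\chi(1)=1.$$
The additional unknowns are small functions $g_j\in H^{m_j}(\TT^{2d})$, $0\le j<R$, whose values are complex square matrices of the size of $X$. They define a symbol $h=\sum h_j$ of order zero by
$$h_0=1+g_0,\qquad h_j=g_jh_0\quad(j\ge1)\qquad\text{on }\TT^d\times S^{d-1}.$$
Let $B$ be one of the fields $B_0,B_{ab}$, and let $b$ be its symbol. The component of degree $-j$ of $h\#b$ is $h_jb_0+\ell_j$, where $\ell_0=0$ and $\ell_j$ involves only $b$ and $h_0,\dots,h_{j-1}$, differentiated at most $R$ times. We lift $B$ to the vector field
\begin{equation}\label{lift}
\dot X=B(X),\qquad\dot g_0=-(1+g_0)\widetilde b_0,\qquad\dot g_j=-\widetilde{\ell_jh_0^{-1}}\quad(j\ge1).
\end{equation}
This field is smooth near $(X_*,0)$ in the real Hilbert space $\mathbb H=H^m\times\prod_jH^{m_j}$. Along it,
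$$\dot h_j=\dot g_jh_0+g_j\dot h_0=-\ell_j-h_jb_0\quad(j\ge1),\qquad\dot h_0=-h_0b_0,$$
that is, $\dot h=-h\#b$.

\emph{Step 2: new coordinates.} Let $T^{\rm r}_a$ be the paraproduct on $\TT^{2d}$ associated with right multiplication by the matrix $a$, and let $k=(1+g_0)^{-1}$. Define $y=(y_X,y_0,\dots,y_{R-1})\in\mathbb H$ by
$$y_X=X-X_*+\re T_{h-1}X,\qquad y_0=g_0+T^{\rm r}_{k-1}g_0,\qquad y_j=g_j\quad(j\ge1).$$
By (P1) this map is smooth. Its differential at $(X_*,0)$ is triangular, with the identity on the diagonal. It therefore has a smooth inverse on a ball $\|y\|_{\mathbb H}<3\varrho$.

We claim that in these coordinates each component of the field \eqref{lift} is bounded in the Sobolev space with $R$ more derivatives. Write $\equiv$ for equality up to a term bounded in that space. For the first component, $B$ is real, so \eqref{pl}, (P1) and (P2) give
$$\dot y_X\equiv\re\big(T_hB+T_{\dot h}X\big)\equiv\re\big(T_hT_b-T_{h\#b}\big)X\equiv0.$$
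For the second, $\widetilde b_0$ is bounded in $H^{m_0+R}$, so (P4) gives $\dot g_0\equiv-T^{\rm r}_{\widetilde b_0}g_0$. Since $\dot k=\widetilde b_0k$, (P2) yields
$$\dot y_0\equiv T^{\rm r}_k\dot g_0+T^{\rm r}_{\dot k}g_0\equiv\big(T^{\rm r}_{\widetilde b_0k}-T^{\rm r}_kT^{\rm r}_{\widetilde b_0}\big)g_0\equiv0.$$
Finally, for $j\ge1$, $\ell_jh_0^{-1}$ is bounded in $C^{m_{j-1}-d-1-R}$, and $m_{j-1}-d-1-R\ge m_j+R$. Hence $\dot y_j\equiv0$, and the claim is proved.

\emph{Step 3: conclusion.} Identify $\mathbb H$ with $\ell^2$ through its real orthonormal Fourier basis, ordered by increasing frequency. The $n$-th vector has frequency $\gtrsim n^{1/(2d)}$ for large $n$. Let $V_0$ and $V_{ab}$ be the lifted fields in the coordinates $y$. By Step 2, their $n$-th coordinates are $O(n^{-R/(2d)})=O(n^{-3})$. The pair $(\eta,\vartheta)$ is constant along $V_{ab}$, so $d\sigma_{ab}(V_{ab})=0$. Thus
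$$V=V_0+\sum_{a,b}\sigma_{ab}V_{ab}$$
satisfies the bounds of Lemma \ref{hilb}, and its trajectories project onto solutions of \eqref{ode}.

The map $y\mapsto\theta=\vartheta\circ\eta^{-1}$ is $C^1$ with values in $C_+$. Its differential has dense range, as one sees by varying $\vartheta$. Composition with this map therefore preserves submersions to $\RR$ and to $\RR^2$. We take for the $F_i$ the submersions covering the thin sets of Proposition \ref{thin}; their zero sets cover the complement of $\mathcal U$. We take for the $\Omega_i$ the functions $\lambda_j+\lambda_k-\lambda_l$, restricted to the open sets where the three frequencies are simple and the differential does not vanish.

Lemma \ref{hilb} now provides $N$-regular solutions on $[0,\tau]$ starting from points $y$ arbitrarily close to $0$. The map $y\mapsto(u,\theta)$ is continuous with values in $H^m$ and sends $0$ to $(u_*,\theta_*)$. This proves the theorem.\qed

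\section{Proofs of the main results}

\subsection{General statement}
For $T>0$ let $\XX_T=\{W_0\in\XX:T^*(W_0)>T\}$. This set is open by the definition of $T^*$.

\begin{thm}\label{general}
Let $T>0$.
\begin{enumerate}
\item Let $W_0\in\XX$ satisfy $I_j(W_0)=0$ for $j>N$. Assume that \eqref{A} has an $N$-regular solution on $[0,T]$ issued from $W_0$. Then $W_0\in\XX_T$, and \eqref{conv} holds for all sequences $\eps_n\to0$ and $W_n(0)\to W_0$.
\item For every $k$, the data which satisfy the assumptions of \textup{(1)} for some $N\ge k$ are dense in $\XX_T$.
\end{enumerate}
\end{thm}

We shall also use the following continuation principle.

\begin{lem}\label{cont}
Let $W_0\in\XX$ with $T^*=T^*(W_0)<\infty$, and let $(u,\theta)$ be a solution of \eqref{A} on $[0,T^*)$ issued from $W_0$. Suppose that \eqref{conv} holds for all $T<T^*$ and all sequences $\eps_n\to0$, $W_n(0)\to W_0$. Then $(u,\theta)$ is unbounded in $H^s$ on $[0,T^*)$.
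\end{lem}

We first deduce Theorem \ref{main} from these two statements.

\subsection{Proof of Theorem \ref{main}}
Let $T>0$ be rational and let $k\ge1$. Define $\mathcal G_{T,k}$ as the set of points of $\XX_T$ for which there exist a neighbourhood $\mathcal O$, numbers $\eps_0,\delta>0$ and a function $Z\in C([0,T];L^2)$ with the following properties. For all data $W\in\mathcal O$ and all $\eps<\eps_0$, the solution $W_\eps$ of \eqref{E} exists on $[0,T]$, and on this interval:
\begin{enumerate}
\item[(a)] $\|(P_{\theta_\eps}v_\eps,\theta_\eps)-Z\|_{L^2}\le1/k$;
\item[(b)] $\lambda_{j+1}(\theta_\eps)-\lambda_j(\theta_\eps)\ge\delta$ and $|I_j(W_\eps)-I_j(W)|\le1/k$ for $j\le k$;
\item[(c)] every solution of \eqref{A} on $[0,T]$ issued from $W$, and bounded by $k$ in $H^s$, stays within $1/k$ of $Z$ in $L^2$.
\end{enumerate}
The set $\mathcal G_{T,k}$ is open by definition. It contains every datum satisfying the assumptions of Theorem \ref{general}(1) with $N\ge k$. To see this, take for $Z$ the regular solution. If (a) or (b) failed for all choices of $\mathcal O,\eps_0,\delta$, we would obtain a sequence contradicting \eqref{conv}. Property (c) follows likewise from Proposition \ref{stab}(2), whose hypothesis on the actions holds because $E$ and $I_1,\dots,I_N$ are continuous at the datum.

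By Theorem \ref{general}(2), $\mathcal G_{T,k}$ is dense in $\XX_T$. By Baire's theorem,
$$\mathcal G=\bigcap_{T,k}\Big(\mathcal G_{T,k}\cup\big(\XX\setminus\overline{\XX_T}\big)\Big)$$
is a dense $G_\delta$ subset of $\XX$.

Let $W_0\in\mathcal G$ and let $T<T^*(W_0)$ be rational. Then $W_0\in\mathcal G_{T,k}$ for all $k$. By (a), $(P_{\theta_n}v_n,\theta_n)$ is a Cauchy sequence in $C([0,T];L^2)$, and its limit $(u,\theta)$ does not depend on the approximating sequence. By (b), the spectrum of $A_{\theta(t)}$ is simple at all times and the actions converge to $I_j(W_0)$. Together with Proposition \ref{aver}, this gives \eqref{conv}.

By \eqref{z} and the uniform $H^s$ bound, $E_>\le C\lambda_{N+1}^{-2s}$. Letting $N\to\infty$ in \eqref{Gtail}, we find $\overline G=G$. Thus $(u,\theta)$ solves \eqref{A}. It is unique by (c). Since the rational number $T<T^*(W_0)$ is arbitrary, these conclusions hold for all $T<T^*(W_0)$. The last assertion of part (1) is Lemma \ref{cont}.\qed

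\subsection{Lifespan of the solutions}
We prove Lemma \ref{cont}. Assume that $(u,\theta)$ is bounded in $H^s$ on $[0,T^*)$. Take any sequences $\eps_n\to0$, $W_n(0)\to W_0$, and fix $T<T^*$.

The set of values $W_n(t)$, $t\le T$, is relatively compact in $C^1$. Let $W$ be the limit of a sequence $W_n(t_n)$, with $n\to\infty$ and $t_n\to t$. By \eqref{conv} and the conservation of the mean of $r$, the slow components of $W$ are $u(t)$, $\bar c_0$ and $\theta(t)$, and its actions are the $I_j(W_0)$. Moreover
$$\sum_j\lambda_j(\theta(t))^{2s+1}I_j(W_0)\lesssim\sum_j\lambda_j(\theta_0)^{2s+1}I_j(W_0)<\infty.$$
By \eqref{eig}, $\|W\|_{H^s}$ is bounded by a constant independent of $T$. Consequently
$$\limsup_{n\to\infty}\|W_n\|_{L^\infty_TW^{1,\infty}}\le K,$$
where $K$ depends neither on $T$ nor on the sequences.

Proposition \ref{energy}(2) then bounds $\limsup_n\|W_n(T)\|_{H^s}$ in the same uniform way. By Proposition \ref{energy}(1), the solutions extend to $[0,T+\delta]$ with a uniform bound, for some $\delta>0$ independent of $T$ and of the sequences. Hence $T^*\ge T+\delta$, which is absurd for $T$ close to $T^*$.\qed

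\subsection{Incompressible limit}
We prove Theorem \ref{general}(1). Let $(u,\theta)$ be the $N$-regular solution, and let $T'\le T$ with $T'<T^*(W_0)$. Consider any limit on $[0,T']$ given by Proposition \ref{aver}, and mark it with a $\sharp$. Let $t_0\le T'$ be the largest time such that, on $[0,t_0]$,
\begin{equation}\label{coin}
(u^\sharp,\theta^\sharp)=(u,\theta),\qquad I_j^\sharp=I_j(W_0)\quad(j\le N),\qquad E_>^\sharp=0.
\end{equation}
These relations hold at $t=0$. Suppose that $t_0<T'$.

For $t$ near $t_0$, the first $N$ frequencies of $\theta^\sharp(t)$ are simple. Let $\Omega=\lambda_j+\lambda_k-\lambda_l$ with $j,k\le N$. If $\Omega(\theta(t_0))\neq0$, then $\Omega(\theta^\sharp(t))\ne0$ near $t_0$. If $\Omega(\theta(t_0))=0$, then $\lambda_l$ is simple and $\Omega(\theta^\sharp(t))$ is $C^1$ near $t_0$. Its derivative at $t_0$ is $-d\Omega(u\cdot\nabla\theta)$, which is nonzero by $N$-regularity. Hence $\theta^\sharp$ meets no resonance on some interval $(t_0,t_0+\delta)$.

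Along $\theta^\sharp$ we have $\lambda_j'=\int\frac{|\nabla\phi_j|^2}{2\lambda_j}\partial_t\theta^\sharp$. On this interval, \eqref{Edot}, \eqref{Gtail} and \eqref{Idot} therefore give
$$\frac d{dt}E_>^\sharp=\int\Big(\overline G-\sum_{j\le N}\frac{I_j^\sharp}{2\lambda_j}|\nabla\phi_j|^2\Big)\partial_t\theta^\sharp-\sum_{j\le N}\lambda_j\frac d{dt}I_j^\sharp\le CE_>^\sharp.$$
By Gronwall's lemma, $E_>^\sharp=0$ there. Then the $I_j^\sharp$ are constant by \eqref{Idot}, and $(u^\sharp,\theta^\sharp)$ solves \eqref{A} by \eqref{Gtail}. Proposition \ref{stab}(2) shows that \eqref{coin} holds beyond $t_0$, a contradiction.

Thus all limit points satisfy \eqref{coin} on $[0,T']$, and \eqref{conv} holds on this interval for the whole sequence. If $T^*(W_0)\le T$, this contradicts Lemma \ref{cont}. So $T<T^*(W_0)$, and we may take $T'=T$.\qed

\subsection{Density of regular solutions}
It remains to prove Theorem \ref{general}(2). Let $\mathcal O\subset\XX_T$ be open and nonempty. After shrinking it, we may assume that the solutions of \eqref{E} with data in $\mathcal O$ and small $\eps$ are bounded by a constant $K$ in $C([0,T];H^s)$. Fix $m$ as in Theorem \ref{liou}.

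Thin sets are meagre in $H^m$. So $\mathcal O$ contains a datum in $H^m$ for which the spectrum of $A_{\theta_0}$ is simple. By \eqref{eig}, its expansion \eqref{exp} converges in $H^s$. Truncating it, we obtain a datum $W_0\in\mathcal O$ with $(u_0,\theta_0)\in H^m$ and $I_j(W_0)=0$ for $j>N$, for some $N\ge k$. We keep these actions fixed from now on.

Simple eigenfunctions depend continuously on $\theta\in H^s$, with values in $H^{s+1}$. Hence there is an open ball $\mathcal B$ of $H^s$, centred at $(u_0,\theta_0)$, such that every $(u_0',\theta_0')\in\mathcal B$ with $\dv u_0'=0$ comes from a datum in $\mathcal O$ with the same actions. By part (1), any $N$-regular solution which starts in $\mathcal B$ and is defined on a subinterval of $[0,T]$ is a limit of solutions of \eqref{E}. It is thus bounded by $K$ in $H^s$.

Let $C$ be the constant of Proposition \ref{stab}(1) for the bound $K+1$, and let $M_0=2\|(u_0,\theta_0)\|_{H^m}$. Let $\tau$ be given by Theorem \ref{liou} for some $M\ge M_0e^{CT}$ such that $\theta\ge1/M$ on $\mathcal B$. Say that a time $t\in(0,T]$ is \emph{reached} if there is an $N$-regular solution in $C([0,t];H^m)$ which starts in $\mathcal B$ and satisfies
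\begin{equation}\label{reach}
\|(u,\theta)(t)\|_{H^m}<M_0e^{Ct}.
\end{equation}
The time $\min(\tau,T)$ is reached, by Theorem \ref{liou} and Proposition \ref{stab}(1).

Suppose that $t<T$ is reached, by a solution $(u,\theta)$. Theorem \ref{liou} gives an $N$-regular solution $(u',\theta')$ on $[t,t+\tau]$ whose value at time $t$ is as close as we wish to $(u,\theta)(t)$ in $H^m$. In particular we may assume that it satisfies \eqref{reach} at time $t$.

The system \eqref{A} is reversible, so we can continue $(u',\theta')$ backward by Remark \ref{lwp}. As long as its $H^s$ norm is at most $K+1$, Proposition \ref{stab} shows that it is bounded in $H^m$ and close to $(u,\theta)$ in $L^2$. By interpolation it is then close to $(u,\theta)$ in $H^s$, and its first $N$ gaps stay bounded below. By a continuity argument, $(u',\theta')$ extends to $[0,t]$ and is arbitrarily close to $(u,\theta)$ in $C([0,t];H^s)$. It is therefore $N$-regular on $[0,t+\tau]$ and starts in $\mathcal B$.

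It follows that $(u',\theta')$ is bounded by $K$ in $H^s$ up to time $\min(t+\tau,T)$. By Proposition \ref{stab}(1), it satisfies \eqref{reach} at that time, which is thus reached. After finitely many steps $T$ is reached. The corresponding datum lies in $\mathcal O$ and satisfies the assumptions of part (1). This completes the proof of Theorem \ref{general}.\qed

\end{document}
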